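\documentclass[12pt]{amsart}
\usepackage{amssymb, array, booktabs}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Fg}{\mathcal{F}_{g}}
\newcommand{\Fgn}{\mathcal{F}_{g,n}}

\begin{document}

\title{Uniruledness of universal $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which moduli spaces of $n$-pointed $K3$ surfaces of genus $g$ are uniruled, for all $g\geq 2$ and $n\geq 1$ except $(g,n)=(42,1)$. Uniruledness stops exactly when a quasi-pullback of the Borcherds form $\Phi_{12}$ gives a canonical form. As an application, we prove O'Grady's generalized Franchetta conjecture for all $g\leq 30$ and for $g=32,33,34,36$.
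\end{abstract}

\maketitle

\section{Introduction}

The moduli spaces $\Fgn$ of $n$-pointed $K3$ surfaces of genus $g$ form a tower of $K3$ fibrations over the $19$-dimensional modular variety $\Fg$. Ma \cite{Ma1}, \cite{Ma2} expressed the pluricanonical forms and the holomorphic differential forms on $\Fgn$ as modular forms, and began the search for the level of the tower at which the Kodaira dimension becomes nonnegative. The purpose of this paper is to find this level. Define $n(g)$ by the following table, and put $n(g)=0$ for the genera not listed.

\begin{center}\small
\begin{tabular}{c|*{15}{c}}\toprule
$g$&2&3&4&5&6&7&8&9&10&11&12&13&14&15&16\\
$n(g)$&56&35&30&21&23&16&15&14&14&9&14&9&9&8&7\\ \midrule
$g$&17&18&19&20&21&22&23&24&25&26&27&28&29&30&31\\
$n(g)$&6&8&5&6&5&6&3&5&4&3&4&4&2&4&1\\ \midrule
$g$&32&33&34&35&36&37&38&39&40&42&45&46&48&&\\
$n(g)$&3&2&3&1&2&1&1&1&1&2&1&1&1&&\\ \bottomrule
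\end{tabular}
\end{center}

\begin{theorem}\label{thm: main}
Let $g\geq 2$ and $n\geq 1$ with $(g,n)\neq(42,1)$.

(1) If $n<n(g)$, then $\Fgn$ is uniruled.

(2) If $n=n(g)$, then $\Fgn$ has positive geometric genus.

(3) If $n>n(g)$, then $\Fgn$ has Kodaira dimension $19$.
\end{theorem}

The main assertion is (1). For $g\leq 22$, the numbers $n(g)$ and part (2) are due to Ma \cite{Ma1}, whose construction also gives the other cases of (2). Part (3) follows from theorems of Kawamata \cite{Ka} and Gritsenko--Hulek--Sankaran \cite{GHS}. The sharpness of $n(g)$ was proved in \cite{Ma1} for $g=3,4,6,12,20$, and for $g=11$ it follows from the work of Barros--Mullane \cite{BM}. Earlier uniruledness results for $\Fgn$, such as those of \cite{FV} and \cite{Ma1}, rest on explicit descriptions of the general $K3$ surface of the given genus. For $g>12$ our proof uses no such description.

We prove (1) as a statement about modular forms. Let $s_g$ be the infimum of $k/m$ over the nonzero modular forms on $\Fg$ of weight $k$ which vanish to order $\geq m>0$ along the $(-2)$-Heegner divisor.

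\begin{theorem}\label{thm: slope}
If $g\leq 30$ or $g=32,33,34,36$, then
\[
18+n(g)<s_g\leq 19+n(g).
\]
\end{theorem}

In these genera, $19+n(g)$ is therefore the least weight of a modular form with determinant character. By the classification in \cite{Ma2}, for $g>2$ a smooth projective model of $\Fgn$ then has a nonzero holomorphic form of degree $\geq 19$ exactly when it is not uniruled, and the first such degree is $19+2n(g)$.

The case $n=1$ has a consequence for algebraic cycles. O'Grady's generalized Franchetta conjecture \cite{OG} predicts that a codimension $2$ cycle on the universal $K3$ surface restricts to a multiple of the Beauville--Voisin class on each fiber. It has been known for a number of genera $g\leq 22$ (\cite{PSY}, \cite{FL}, \cite{Lu}, \cite{Me}).

\begin{corollary}\label{cor: Franchetta}
The generalized Franchetta conjecture holds for every $g\leq 30$ and for $g=32,33,34,36$.
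\end{corollary}

The proof of Theorem \ref{thm: slope} combines two known ideas. The first is that the weight of a modular form is the volume of its divisor. This was applied to uniruledness by Gritsenko--Hulek \cite{GH}; see also \cite{Pe}, \cite{BBFW}. By itself it gives only a bound of about $75/\sqrt{g-1}$. The second, familiar from the moduli of curves (e.g., \cite{FP}), is that curves covering a special divisor can force a section to vanish along it. Our curves are anticanonical pencils with reducible base curve on five types of Fano threefolds. They cover Noether--Lefschetz divisors in $\Fg$ for many $g$ at once, and these divisors carry the missing volume.

Two points are left open. We do not decide whether $\mathcal{F}_{42,1}$ is uniruled, and we do not compute the Kodaira dimension at $n=n(g)$.

In \S\ref{ssec: slope} we reduce Theorem \ref{thm: main} to Theorem \ref{thm: slope}. The volume inequality is proved in \S\ref{ssec: volume} and the pencils are constructed in \S\ref{ssec: pencil}. They are combined in \S\ref{ssec: bound} and \S\ref{ssec: special}. Corollary \ref{cor: Franchetta} is proved in \S\ref{ssec: cycle}.

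\section{Proof}

\subsection{Slope of modular forms}\label{ssec: slope}

Let $\Lambda$ be an even hyperbolic lattice of rank $\rho\leq 3$. It has a primitive embedding in the $K3$ lattice $\Lambda_{K3}$, unique up to isometry. Let $T=\Lambda^{\perp}$, let $\D_\Lambda$ be its period domain, and let $\Gamma_\Lambda$ be the kernel of ${\rm O}^+(T)\to{\rm O}(T^\vee/T)$. The hyperplanes of $\D_\Lambda$ orthogonal to $(-2)$-vectors of $T$ are called \textit{mirrors}. We define $s(\Lambda)$ as the infimum of $k/m$ over the nonzero modular forms of weight $k$ for $\Gamma_\Lambda$ which vanish to order $\geq m>0$ on all mirrors. Characters can be removed by taking powers. We put $d=g-1$, so that $s_g=s(\Z h)$ with $h^2=2d$.

For a vector $H$ of positive norm we write
\[
\Delta_H(\beta)=(H,\beta)^2-H^2\beta^2 .
\]
If $H\in\Lambda$ is primitive, this is a positive definite form on $\Lambda/\Z H$.

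\begin{proposition}\label{prop: uniruled}
If $n\geq 1$ and $s_g>19+n$, then $\Fgn$ is uniruled.
\end{proposition}

\begin{proof}
The case $(g,n)=(2,1)$ is clear. Otherwise, let $X$ be a smooth projective model with a morphism $\pi$ to the Baily--Borel compactification $\bar{\Fg}$, and let $\lambda$ be the Hodge bundle. Suppose that $X$ is not uniruled. Then $K_X$ is pseudo-effective by \cite{BDPP}. The general fiber of $\pi$ has a model with canonical singularities and torsion canonical class, so $X$ has a good minimal model over $\bar{\Fg}$ (\cite{HX} Theorem 2.12). Its canonical class is the pullback of a pseudo-effective $\Q$-divisor on a birational model of $\bar{\Fg}$. Since $\lambda$ is big, $mK_X+l\pi^*\lambda$ has a nonzero section with $l/m$ arbitrarily small.

We pull this section back to the $n$-fold universal family over the period domain, as in \cite{Ma1} Theorem 1.1. The canonical bundle of this family is the pullback of $\lambda^{19+n}$, and the map to $\Fgn$ is ramified over the mirrors. We obtain a modular form of weight $(19+n)m+l$ vanishing to order $\geq m$ on the mirrors. Hence $s_g\leq 19+n$.
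\end{proof}

Next we recall the quasi-pullback of $\Phi_{12}$ (\cite{BKPS}, \cite{GHS} \S6). Let $v$ be a primitive vector of norm $2d$ in the positive definite $E_8$ lattice, orthogonal to exactly $N>0$ positive roots. It gives a cusp form $F_v$ on $\Fg$ of weight $12+N$ and character $\det$. The divisor of $F_v$ is the sum of the mirrors, each taken once, and of some \textit{extra hyperplanes} with positive multiplicities. These are the $\beta^\perp$, for $\beta\in\Lambda_{K3}$ with $\Delta_h(\beta)>0$, such that
\begin{equation}\label{eqn: extra}
(h,\beta)=(v,y),\quad \beta^2=y^2-2\quad\text{for some } y\in E_8\setminus\Z v .
\end{equation}
In particular $\Delta_h(\beta)<4d$.

Let $\omega_1,\dots,\omega_8$ be the fundamental weights in Bourbaki's numbering. For $g\geq 23$ we take the following $v$, where for example $488$ means $\omega_4+2\omega_8$.

\begin{center}\small
\begin{tabular}{c|*{11}{c}}\toprule
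$g$&23&24&25&26&27&28&29&30&31&32&33\\
$v$&48&57&127&36&378&268&158&238&47&488&126\\ \midrule
$g$&34&35&36&37&38&39&40&42&45&46&48\\
$v$&35&368&258&148&157&237&46&125&367&257&1488\\ \bottomrule
\end{tabular}
\end{center}

\noindent
Deleting the indicated nodes from the Dynkin diagram gives $N=7+n(g)$. Vectors with $N=7+n(g)$ for $g\leq 22$ are given in \cite{Ma1}. Thus $F_v$ has weight $19+n(g)$. This proves the upper bound in Theorem \ref{thm: slope}, and also Theorem \ref{thm: main} (2) by \cite{Ma1} Theorem 1.1.

When $n(g)=0$, we have $\kappa(\Fg)\geq 0$ by \cite{GHS}. So $\kappa(\mathcal{F}_{g,n(g)})\geq0$ for every $g$. The $K3$ fibration $\mathcal{F}_{g,n+1}\to\Fgn$ has variation $19$. By \cite{Ka} Theorem 1.1, $\kappa(\Fgn)\geq 0$ therefore implies $\kappa(\mathcal{F}_{g,n+1})\geq 19$. The opposite inequality is easy addition over $\Fg$. This proves (3).

By Proposition \ref{prop: uniruled}, only the lower bound in Theorem \ref{thm: slope} remains.

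\subsection{Volume of Noether--Lefschetz divisors}\label{ssec: volume}

Let $\Lambda\subset\Lambda'$ be a primitive extension of even hyperbolic lattices of corank $1$. A generator of $\Lambda'/\Lambda$ projects to a primitive vector $x$ of $T^\vee=\Lambda_{K3}/\Lambda$. We have $\D_{\Lambda'}=x^\perp$ and $-x^2=|\det\Lambda'/\det\Lambda|$.

Suppose that $F$ has weight $k$, vanishes to order $\geq m$ on the mirrors, and has order $a$ along $x^\perp$. The restriction of $F(\omega)/(x,\omega)^a$ to $x^\perp$ is a nonzero modular form of weight $k+a$ for $\Gamma_{\Lambda'}$. It vanishes to order $\geq m$ on the mirrors of $\D_{\Lambda'}$. Therefore
\begin{equation}\label{eqn: forced}
a\geq m\,s(\Lambda')-k .
\end{equation}

Now let $\rho\leq 2$ and $D=|\det\Lambda|$. We put
\[
c(\Lambda)=149.8/\sqrt{d}\quad(\Lambda=\langle 2d\rangle),\qquad c(\Lambda)=259/\sqrt{D}\quad(\rho=2).
\]

\begin{proposition}\label{prop: volume}
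Let $\Lambda\subset\Lambda_i$ be extensions as above, pairwise non-isomorphic over $\Lambda$, such that no $(-2)$-vector of $\Lambda_i$ is orthogonal to $\Lambda$. Let $D_i=|\det\Lambda_i|$. Put $\epsilon_i=1/2$ if the class of the corresponding vector $x_i$ in $T^\vee/T$ has order $\leq 2$, and $\epsilon_i=1$ otherwise. Then
\begin{equation}\label{eqn: volume}
s(\Lambda)\geq c(\Lambda)\left(\frac12+\sum_i\epsilon_i\Bigl(\frac{D_i}{2D}\Bigr)^{10-\rho/2}\max\bigl(0,\,s(\Lambda_i)-s(\Lambda)\bigr)\right).
\end{equation}
\end{proposition}

\begin{proof}
We measure $\Gamma_\Lambda$-invariant divisors by their degree with respect to $\lambda$, normalized so that the divisor of a modular form of weight $k$ has volume $k$. Put $w=11-\rho/2$. Let $\mu\in T^\vee/T$ and $q>0$ with $q+\mu^2/2\in\Z$. The volume of the divisor $\sum x^\perp$, summed over $x\in\mu+T$ with $x^2=-2q$, is given by a coefficient of the Eisenstein series of weight $w$ (\cite{Ku}). By \cite{BK} it equals
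\[
\frac{(2\pi)^w q^{w-1}}{\Gamma(w)\sqrt{D}}\prod_p\delta_p ,
\]
where $\delta_p$ is the density of solutions of $x^2/2=-q$ in $\mu+T\otimes\Z_p$. By M\"obius inversion, the same formula holds if we count only primitive vectors of $T^\vee$ on both sides.

The lattice $T$ has a unimodular summand of rank $2r$, with $r=10$ if $\rho=1$ and $r=6$ if $\rho=2$. Over $\Z_p$ this summand is split, and its primitive vectors represent every value with density $\geq 1-p^{-r}$. So the product of the primitive densities is at least $\zeta(r)^{-1}$. Since
\[
\frac{(2\pi)^{21/2}}{\sqrt2\,\Gamma(21/2)\zeta(10)}>149.8,\qquad \frac{(2\pi)^{10}}{\Gamma(10)\zeta(6)}>259,
\]
the sum over primitive vectors has volume $\geq c(\Lambda)q^{w-1}$. These vectors form one $\Gamma_\Lambda$-orbit by the Eichler criterion. Each hyperplane is counted twice if $2\mu=0$ and once otherwise.

Hence the mirrors have volume $\geq c(\Lambda)/2$, and the orbit of $\D_{\Lambda_i}$ has volume $\geq\epsilon_ic(\Lambda)(D_i/2D)^{w-1}$. These divisors have no common component. We add their contributions to ${\rm div}(F)$ using \eqref{eqn: forced}, divide by $m$, and let $k/m$ tend to $s(\Lambda)$.
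\end{proof}

When $\Lambda=\langle2d\rangle$, the condition on $(-2)$-vectors holds if $D_i\neq d,4d$, and we have $\epsilon_i=1$ if $d\nmid D_i$.

\subsection{Pencils on Fano threefolds}\label{ssec: pencil}

By a $\Lambda$-\textit{pencil} we mean a smooth projective threefold $Z$ with a morphism $f\colon Z\to\proj^1$ whose fibers are anticanonical $K3$ surfaces with at most rational double points, such that $\Lambda$ is the saturation of the image of ${\rm Pic}(Z)$ in $H^2$ of a smooth fiber. We put
\[
k(Z)=24-e(Z)/2,
\]
where $e$ is the topological Euler number.

Since $f_*K_{Z/\proj^1}=\mathcal{O}(1)$, a modular form of weight $k$ pulls back to a section of $\mathcal{O}(k)$. Near each $t_0\in\proj^1$, the period $\omega_t$ of a local generator is holomorphic after a base change of bounded degree. We define the intersection number of $Z$ with a locally finite $\Gamma_\Lambda$-invariant sum of hyperplanes $x^\perp$ as the sum of the numbers ${\rm ord}_{t_0}(x,\omega_t)$. These are rational numbers with bounded denominators.

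\begin{lemma}\label{lem: degree}
The intersection number of $Z$ with the mirrors is $k(Z)$. Hence, if the $\Lambda$-pencils with $k(Z)=k_0$ are Zariski dense in $\Gamma_\Lambda\backslash\D_\Lambda$, then $s(\Lambda)\geq k_0$.
\end{lemma}

\begin{proof}
As $\Lambda$ contains an $f$-ample class, the mirrors through $\omega_{t_0}$ come exactly from the root system of the singularities of the fiber. The product $\prod_{r>0}(r,\omega)^2$ is the equation of the discriminant in the deformation space of this fiber. Since $Z$ is smooth, its order at $t_0$ is the total Milnor number of the fiber. These numbers add up to $48-e(Z)$.
\end{proof}

Let $V$ be a smooth Fano threefold with very ample $A=-K_V$. Blowing up the base curve $B$ of a Lefschetz pencil in $|A|$ gives $k(Z)=23-e(V)/2+g(B)$. Take for $V$ the space $\proj^3$, a quadric, an intersection of two quadrics, the quintic del Pezzo threefold, and the prime Fano threefolds of genus $7,8,9,10,12$. Their Euler numbers are $4,4,0,4,-10,-6,-2,0,4$ (\cite{IP}), so
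\[
k(Z)=54,\ 49,\ 40,\ 42,\ 35,\ 34,\ 33,\ 33,\ 33 .
\]
Their anticanonical surfaces dominate $\Fg$ for $g=3,\dots,10,12$ respectively (\cite{Be}). Thus
\begin{equation}\label{eqn: small g}
s_g\geq 19+n(g)\qquad(3\leq g\leq 10,\ g=12).
\end{equation}
We now let the base curve break into two components.

\begin{lemma}\label{lem: two curves}
Let $S\in|A|$ be smooth and let $C\subset S$ be a smooth irreducible curve such that ${\rm Pic}(V)_\Q\oplus\Q C\simeq NS(S)_\Q$. Assume that $C'=A|_S-C$ is base point free, and is either ample or the fiber class of an elliptic fibration with irreducible fibers. Then there are $NS(S)$-pencils with
\[
k(Z)=22-e(V)/2+g(C)+g(C')
\]
having a fiber arbitrarily close to $S$.
\end{lemma}

\begin{proof}
Let $W$ be the blow-up of $V$ along $C$. The system $|-K_W|$ cuts out $|C'|$ on $S$, so it defines a morphism $\phi$. A general pencil $\ell_0$ in this system, viewed on $V$, has nodal base curve $B=C\cup C'$, where $C'$ now denotes a smooth curve.

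We first show that all members of $\ell_0$ are normal. Otherwise the non-normal members form a hypersurface in $|-K_W|$. Suppose that a member of $\ell_0$ is singular along an irreducible curve $\Sigma$. Then $\Sigma$ meets $B$, necessarily in nodes, so it meets $C$. On $W$ it is disjoint from the smooth base curve $C'$, so it is contracted by $\phi$. Being singular at a given point $p\in C$ means containing the exceptional line over $p$, which is a condition of codimension $2$. Hence the curves $\Sigma$ move.

Since ${\rm Pic}(W)$ injects in $NS(S)$, no divisor is contracted to a point by $\phi$. So the points $\phi(\Sigma)$ move too. A general member $S'$ of $|-K_W|$ then contains such a curve $\Sigma$. On $S'$ we have $(\Sigma,C')=0$, and $2\Sigma$ is contained in a member of $|C'|$. This contradicts the assumption on $C'$, which persists on $S'$.

Let $N=\dim|A|=p_a(B)+1$ and $\gamma=g(C)+g(C')$. The curve $B$ has $N-\gamma$ nodes. Let $\mathcal{P}$ be the set of pencils in $|A|$ near $\ell_0$ for which all nodes persist. Then
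\[
\dim\mathcal{P}\geq(2N-2)-(N-\gamma)=N-2+\gamma ,
\]
and the members of these pencils are normal.

Let $\mathcal{B}\subset|A|$ be the locus of surfaces having a singular point with Hessian of rank $\leq1$. The conormal variety of $V$ is smooth of dimension $N-1$, and the kernel of the differential of its projection to $|A|$ is the kernel of the Hessian. Therefore $\dim\mathcal{B}\leq N-3$.

A fixed normal surface $S_0$ belongs to a family of pencils of $\mathcal{P}$ of dimension at most $\gamma$. Indeed, the base curve is a nodal Cartier divisor on $S_0$, so $S_0$ has only $A_i$-singularities along it. After these are resolved, each of the two components has normal bundle equal to its canonical bundle, and so moves in dimension at most its genus. It follows that a general pencil in $\mathcal{P}$ avoids $\mathcal{B}$, and its members have only $A_i$-singularities.

We obtain $Z$ by blowing up the two components of the base curve successively, in either order. The fibers are crepant partial resolutions of the members, and $e(Z)=e(V)+4-2\gamma$.
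\end{proof}

To apply this to prime Fano threefolds, we need a restriction on their hyperplane sections.

\begin{lemma}\label{lem: exclusion}
Let $(V,H)$ be a prime Fano threefold of degree $2a$ with $a=9$ or $11$. Let $S$ be the minimal resolution of a hyperplane section with at most rational double points. Then no $\beta\in NS(S)$ satisfies $0<\Delta_H(\beta)<4a$.
\end{lemma}

\begin{proof}
We may assume that $1\leq j=(H,\beta)\leq a$. For $a=11$, the pair $(j,\beta^2)$ is $(j,0)$ with $j\leq6$, $(j,2)$ with $j=7,8,9$, or $(j,4)$ with $j=10,11$. The pair $(9,2)$ satisfies \eqref{eqn: extra} for $v=\omega_1+\omega_2$, and the others do for $v=\omega_6+\omega_8$. For $a=9$, the pairs are $(j,0)$ with $j\leq5$, $(7,2)$, $(8,2)$ and $(9,4)$, and we take $v=\omega_1+\omega_7$. In each case $y$ is conjugate to $\omega_8$, $\omega_1$ or $\omega_7$ under the Weyl group.

These three forms $F_v$ have weight $33$. They do not vanish at a very general member of $|H|$, which has Picard number $1$. On a Lefschetz pencil the mirrors account for all $33$ zeros, so the pencil meets no extra hyperplane. The extra hyperplanes thus cut out a divisor on an open set of $|H|$ which misses a general line. This divisor is empty.
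\end{proof}

We denote by $[a,u,c]$ the lattice with basis $H,C$ and norm $2(ax^2+uxy+cy^2)$ at $xH+yC$. Its discriminant is $D=u^2-4ac$.

\begin{proposition}\label{prop: rank two}
For the following $\Lambda$, the $\Lambda$-pencils obtained from $V$ by Lemma \ref{lem: two curves} are Zariski dense, and so $s(\Lambda)\geq k(Z)$.

\begin{center}\small\upshape
\begin{tabular}{llc}\toprule
$V$&$\Lambda$&$k(Z)$\\ \midrule
quadric&$[3,7,0]$&$28$\\
quadric&$[3,8,-1]$&$23$\\
quintic del Pezzo&$[5,8,0]$&$26$\\
prime of degree $18$&$[9,u,0]$, $6\leq u\leq9$&$33-u$\\
prime of degree $22$&$[11,u,0]$, $7\leq u\leq11$&$33-u$\\
prime of degree $22$&$[11,u,-1]$, $2\leq u\leq10$&$31-u$\\ \bottomrule
\end{tabular}
\end{center}
\end{proposition}

\begin{proof}
Let $S$ be a $K3$ surface with $NS(S)=\Lambda$ and $H$ ample. Put $C'=rH-C$, where $r$ is the index of $V$. Both $C$ and $C'$ attain the minimum $D$ of $\Delta_H$ outside $\Z H$. So any class with the same norm as one of them and smaller positive degree is a multiple of $H$. The norms of $C$ and $C'$ exclude this. Hence $C'$ is nef, and $C$ is either a $(-2)$-curve or an elliptic fiber class. We have $0\leq 2C'^2<D$, so $C'$ is ample if $C'^2>0$. It is base point free by \cite{SD}, since $D\neq1$. Elliptic fibers are irreducible because $\rho=2$. It remains to embed such surfaces $S$ in a smooth $V$.

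In the first three cases, we make $H$ nef by reflections. The bound $D\geq49$ excludes $(-2)$-vectors orthogonal to $H$, curves of degree $\leq 4$, and curves of genus $2$ and degree $5$. So $H$ is very ample by \cite{SD}. If $H^2=6$, the quadric containing $S$ is smooth, since the planes on a singular quadric would cut out curves of degree $\leq3$. If $H^2=10$, then $S$ is Brill--Noether general and has no elliptic quartic, so it lies on the smooth quintic del Pezzo threefold (\cite{Mu}, \cite{GLT} \S2).

Now let $V$ be prime of degree $2a$. Let $U\subset\mathcal{F}_{a+1}$ be the set of hyperplane sections of such threefolds with at most rational double points. This set is open by the argument of \cite{Be}. Namely, the deformation space of $(V,S)$ is smooth, and the cokernel of its tangent map to that of $S$ embeds in $H^2(T_V(-S))=H^{2,2}(V)$, which has dimension $1$. So it suffices to find one point of $U$ whose N\'eron--Severi lattice contains $\Lambda$. The inclusion is then primitive by Lemma \ref{lem: exclusion}, as $D<16a$.

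We use induction on $u$. A smooth conic is cut out on $V$ by its plane, so it lies on a smooth hyperplane section. This gives $[11,2,-1]$. Next, $V$ has a globally generated bundle of rank $2$ with $c_1=H$ and $c_2$ of degree $(a+3)/2$ (\cite{KPS} Theorem B.1.1). For general sections $\sigma,\sigma'$, the surface $\sigma\wedge\sigma'=0$ is smooth, and the curve $\sigma=0$ on it has self-intersection $0$. This gives $[9,6,0]$ and $[11,7,0]$.

For the inductive step, take an $[a,u,c]$-pencil $Z$ in which $C$ is blown up first. Let $E,E'$ be the exceptional divisors, so that the fiber class is $H-E-E'$. The lines on $V$ sweep out an ample divisor (\cite{IP}), so some line meets $C$. Let $l\subset Z$ be its strict transform. Since the fiber class is nef, $(E,l)=1$ and $l$ lies in a fiber. On the resolution of this fiber, $E+l$ has degree $u+1$ and norm $2c$. This gives $[a,u+1,c]$.
\end{proof}

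\subsection{The lower bound}\label{ssec: bound}

We prove Theorem \ref{thm: slope} for $g\neq28,29$. For $g=2$, Proposition \ref{prop: volume} with no extension gives $s_2\geq74.9$. The other cases with $g\leq 10$ or $g=12$ are \eqref{eqn: small g}. In the remaining cases we suppose that $s_g\leq18+n(g)$.

Each entry of the next table is a lattice $\Lambda_1$ from Proposition \ref{prop: rank two} with a primitive vector $h=xH+yC$ of norm $2d$. In every case $k(Z)=19+n(g)$ and $D_1>4d$.

\begin{center}\small
\begin{tabular}{ccc|ccc}\toprule
$g$&$\Lambda_1$&$(x,y)$&$g$&$\Lambda_1$&$(x,y)$\\ \midrule
11&$[3,7,0]$&$(1,1)$&23&$[11,11,0]$&$(1,1)$\\
13&$[3,7,0]$&$(12,-5)$&24&$[11,7,-1]$&$(1,3)$\\
14&$[11,3,-1]$&$(1,1)$&25&$[11,10,0]$&$(2,-1)$\\
15&$[11,4,-1]$&$(1,1)$&26&$[11,9,-1]$&$(1,2)$\\
16&$[11,5,-1]$&$(1,1)$&27&$[11,8,-1]$&$(1,3)$\\
17&$[11,6,-1]$&$(1,1)$&32&$[11,9,-1]$&$(1,4)$\\
19&$[9,9,0]$&$(1,1)$&33&$[11,10,-1]$&$(1,3)$\\
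20&$[11,6,-1]$&$(1,2)$&36&$[11,10,-1]$&$(1,4)$\\
21&$[11,9,0]$&$(1,1)$&&&\\ \bottomrule
\end{tabular}
\end{center}

\noindent
So \eqref{eqn: volume} gives $s_g\geq149.8/\sqrt d>18+n(g)$, a contradiction.

For four more genera we use extensions with $D_i<4d$ and $\epsilon_i=1$. The last column is the resulting lower bound for the right side of \eqref{eqn: volume}.

\begin{center}\small
\begin{tabular}{clccc}\toprule
$g$&$\Lambda_i$ and $(x,y)$&$k(Z)$&$18+n(g)$&bound\\ \midrule
18&$[11,3,-1]$, $(2,9)$; \ $[3,7,0]$, $(1,2)$&28&26&28.2\\
22&$[5,8,0]$, $(1,2)$; \ $[5,8,0]$, $(3,-1)$&26&24&26.2\\
30&$[11,7,-1]$, $(2,-1)$; \ $[11,9,0]$, $(1,2)$&24&22&22.5\\
34&$[11,11,0]$, $(1,2)$&22&21&24.4\\ \bottomrule
\end{tabular}
\end{center}

\noindent
The two extensions for $g=22$ are not isomorphic, because generators of $\Lambda_i/\Z h$ have $h$-degree $\pm8$ and $\pm20$ modulo $42$ respectively. Each row is again a contradiction.

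\subsection{Genus $28$ and $29$}\label{ssec: special}

In genus $29$ we apply the volume inequality twice.

\begin{proposition}
We have $s_{29}>20$.
\end{proposition}

\begin{proof}
Let $\Lambda_2$ be the lattice with basis $h,e,\gamma$ and Gram matrix
\[
\begin{pmatrix}56&10&4\\10&0&0\\4&0&-2\end{pmatrix},
\]
and let $\Lambda_1=\langle h,e\rangle$. Their discriminants are $200$ and $100$. We first show that $s(\Lambda_2)\geq21$. The vectors
\[
H=h-2e-\gamma,\qquad R=e-\gamma,\qquad C=2h-4e-3\gamma
\]
form a basis with $H^2=6$, $R^2=C^2=-2$, $(H,R)=4$ and $(H,C)=(R,C)=6$. The form
\[
\Delta_H(xR+yC)=28x^2-24xy+48y^2
\]
has determinant $1200$. Its nonzero values below $100$ are $28,48,52$, taken at $\pm R,\pm C,\pm(R+C)$.

Let $S$ be a $K3$ surface with $NS(S)=\Lambda_2$ and $H$ nef. As in the proof of Proposition \ref{prop: rank two}, $H$ embeds $S$ in a smooth quadric. The only $(-2)$-classes of degree between $0$ and $7$ are $R$, $C$ and $2H-C$. Hence $R$ is an irreducible curve, and so is $C$ because $(R,C)\geq0$. The quartic $R$ spans $\proj^4$, since $S$ has no curve of degree $\leq 2$.

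The class $C'=3H-R-C$ has norm $2$ and degree $8$. Its products with the above three classes are $8,14,2$, so it is nef. It is base point free because it pairs evenly with $\Lambda_2$. If a $(-2)$-class $\delta$ of degree $j$ were orthogonal to $C'$, then $\Delta_H$ would have Gram determinant $624-12j^2$ on $C',\delta$. This is neither $0$ nor $\geq1200$, so $C'$ is ample.

The blow-up $V$ of the quadric along $R$ has $e(V)=6$, and $-K_V$ is very ample because $R$ is cut out by quadrics. Lemmas \ref{lem: degree} and \ref{lem: two curves} now give $s(\Lambda_2)\geq21$.

For the extension $\Lambda_1\subset\Lambda_2$ we have $x=\gamma-\frac25e$, which has norm $-2$ and class of order $5$. Proposition \ref{prop: volume} gives
\[
s(\Lambda_1)\geq25.9\,\bigl(1/2+21-s(\Lambda_1)\bigr),
\]
so $s(\Lambda_1)\geq20.7$. If $s_{29}\leq20$, the same proposition for $\Z h\subset\Lambda_1$ gives
\[
s_{29}\geq\frac{149.8}{\sqrt{28}}\left(\frac12+0.7\Bigl(\frac{100}{112}\Bigr)^{19/2}\right)>20.8,
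\]
which is absurd.
\end{proof}

In genus $28$ we use a pencil lying on a mirror. It gives $s_{28}\geq 22$ directly, and the point is to make this inequality strict.

\begin{proposition}
We have $s_{28}>22$.
\end{proposition}

\begin{proof}
Let $\Lambda=[11,8,-1]$ and $h=H+4C$. Then $h^2=54$ and $(h,C)=0$, so $\D_\Lambda$ is a mirror in $\D_{\Z h}$. Let $Z$ be a very general pencil from Proposition \ref{prop: rank two}, with $k(Z)=23$. We blow up $C$ last. Then the class $C$ is represented in every fiber by an irreducible curve in the smooth locus.

We say that a hyperplane $\beta^\perp$ of $\D_{\Z h}$ has \textit{type} $j$ if $j=(h,\beta)$ satisfies $1\leq j\leq27$ and $0<\Delta_h(\beta)<108$. In this case $\Delta=\Delta_h(\beta)$ is the residue of $j^2$ modulo $108$.

\begin{claim}
The pencil $Z$ meets a hyperplane of type $8$, $9$ or $20$.
\end{claim}

\begin{proof}
Take $v=\omega_2+\omega_6+\omega_8$. The form $F_v$ has weight $23$, so $F_v/(C,\omega)$ has weight $24$ on $\D_\Lambda$. The mirrors of $\D_\Lambda$, taken once, account for only $23$ of its zeros on $Z$. Hence $Z$ meets either an extra hyperplane of $F_v$, or a mirror $r^\perp$ with $r\perp h$ and $(r,C)=-1$. In the second case $r$ would be an effective class of $H$-degree $4$ meeting the irreducible octic $C$ negatively, which is impossible.

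So some fiber carries a class $\beta$ defining an extra hyperplane. Let $j$ be its type. The maxima of $(v,y)$ over vectors $y\in E_8$ of norm $2,4,10,14$ are $9,13,22,26$. They are attained at $\omega_8,\omega_1,\omega_1+\omega_8,\omega_3$. By \eqref{eqn: extra} it follows that $j\neq10,14,23,27$.

Put $t=(\beta,C)$. The hyperbolic lattice $\langle h,C,\beta\rangle$ has determinant $2\Delta-54t^2$, so $|t|\leq1$. For $i\in\Z$ we have
\[
108\,\Delta_H(\beta+iC)=44\Delta-1188t^2+(8j-54t+108i)^2 .
\]
By Lemma \ref{lem: exclusion}, the right side is $\geq4752$ for every $i$. Among the remaining $j$, this holds only when $t=0$ and $j=7,8,9,20$. If $j=7$, then $C-\beta$ is an effective class of $H$-degree $1$ with $(C-\beta,C)=-2$, which is again impossible.
\end{proof}

For $j=8,9,20$, the lattice $\langle h,\beta\rangle$ is isometric to $[11,8,0]$, $[9,9,0]$, $[3,8,-1]$ respectively. It is primitive. Indeed, otherwise the hyperplane would be defined by a class with $\Delta\leq 81/4$, and the displayed identity would contradict Lemma \ref{lem: exclusion}. By Proposition \ref{prop: rank two}, these three lattices have $s\geq23$.

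Now let $F$ have weight $k<23m$ and order exactly $m$ along the mirrors, which form a single orbit for $d=27$. By \eqref{eqn: forced}, $F$ has order $\geq23m-k$ along the hyperplanes of the claim. We choose $Z$ so that $F/(C,\omega)^m$ does not vanish identically on it. Its intersection number with these hyperplanes is at least a universal constant $\iota>0$. Counting zeros, we obtain
\[
k+m\geq23m+\iota(23m-k).
\]
Thus $k/m\geq22+\iota/(1+\iota)$.
\end{proof}

This completes the proofs of Theorems \ref{thm: slope} and \ref{thm: main}.

\subsection{Zero-cycles}\label{ssec: cycle}

We prove Corollary \ref{cor: Franchetta}. Lu \cite{Lu} deduces the conjecture from a rational connectedness hypothesis, using the cohomological version due to Bergeron--Li \cite{BL}. We follow this strategy and check that uniruledness is enough. By \cite{PSY} we may assume that $g>2$. Let $\pi\colon X\to Y$ be a morphism of smooth projective varieties birational to $\mathcal{F}_{g,1}\to\Fg$. The variety $X$ is uniruled by Theorem \ref{thm: main}. We use rational coefficients.

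\begin{lemma}\label{lem: MRC}
All points of a general fiber $X_y$ are rationally equivalent in $X$.
\end{lemma}

\begin{proof}
We may assume that the maximal rationally connected fibration is a morphism $\phi\colon X\to X'$ with $X'$ smooth and projective. Then $\dim X'<21$, and $X'$ is not uniruled (\cite{GrHS}). It suffices to show that $\phi(X_y)$ is a point. It is not a curve, since such a curve would be rational.

Suppose that it is a surface. This surface is not uniruled, so it is birational to a $K3$ or Enriques surface. It determines the rational transcendental Hodge structure of $X_y$, because in the Enriques case the map lifts to the $K3$ cover. Hence $y\mapsto\phi(X_y)$ is generically finite, and $T_yY$ injects in the space of normal vector fields along $\phi(X_y)$.

These fields generically span the normal sheaf, whose rank is less than $19$. So, for a general $x\in X_y$, a nonzero one vanishes at $x$. Completing it to a generic basis, we obtain a nonzero section of $K_{X_y}-\phi^*K_{X'}$ which vanishes at $x$. Its divisor has positive degree with respect to the polarization of the $K3$ surface. This contradicts the pseudo-effectivity of $K_{X'}$.
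\end{proof}

Let $z\in CH^2(X)$ have degree $0$ on the fibers. By specialization, it suffices to show that $z$ vanishes on the generic fiber. We may modify $z$ by vertical cycles, that is, cycles not dominating $Y$.

By \cite{BL} Theorem 1.2.1, the cohomology class of $z$ vanishes on $X_U=\pi^{-1}(U)$ for some dense open $U\subset Y$. We may assume that $\pi$ is the smooth universal family over $U$ and that $X\setminus X_U$ is a divisor. Let $E$ be a resolution of this divisor. The class of $z$ comes from a Hodge class in $H^2(E)$, which is algebraic. So we may assume that $z$ is homologically trivial.

The local system $\mathbb{V}=R^2\pi_*\Q$ extends over the orbifold $\Gamma_{\Z h}\backslash\D_{\Z h}$, and its $H^1$ there vanishes because $\Gamma_{\Z h}$ is an irreducible lattice of higher rank (\cite{Mar} Chapter IX). By the residue sequence, $H^1(U,\mathbb{V})$ is pure of weight $4$. Therefore the image of $H^3(X)$ in $H^3(X_U)$ lies in $\pi^*H^3(U)$.

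Choose $M\in CH^2(X)$ of fiber degree $1$, and consider the correspondence $\theta=1-\pi^*\pi_*(M\cdot)$. It maps $H^3(X)$ into the kernel of restriction to $X_U$, which is the Gysin image of $H^1(E)$. So the Abel--Jacobi invariant of $\theta z$ comes from ${\rm Pic}^0(E)$. Since $z-\theta z$ is vertical, we may assume that $z$ has trivial Abel--Jacobi invariant.

By Lemma \ref{lem: MRC}, the transpose of $\theta$ kills a general point of $X$. By Bloch--Srinivas \cite{BS}, the action of $\theta$ on $CH^2(X)$ then factors through a correspondence to ${\rm Pic}(E')$, where $E'$ is a resolution of a divisor of $X$. The image of $z$ in ${\rm Pic}(E')$ is homologically and Abel--Jacobi trivial, so it is zero. Thus $\theta z=0$, and $z$ is vertical. This proves Corollary \ref{cor: Franchetta}.

\end{document}
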